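\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\gr}{\mathsf{g}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{Solving Connection Laplacian Systems\\ in Linear Work and Polylogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that solves a system of equations in a connection Laplacian, or in any Hermitian block diagonally dominant matrix with $m$ nonzero blocks of fixed size, to accuracy $\epsilon$. Its expected work is $O(m\log(1/\epsilon))$ and its expected depth is $\log^{O(1)}m\cdot\log(1/\epsilon)$, including all preprocessing. This removes every logarithmic factor in the dimension from the work of the sparsified multigrid algorithm of Kyng, Lee, Peng, Sachdeva and Spielman, and it lowers the total depth from $n^{o(1)}$ to polylogarithmic.

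The same bounds hold when the edges carry arbitrary multiples of unitary matrices. In particular, they hold for every least squares problem with at most two unknowns per equation, whatever its condition number.
\end{abstract}

\section{Introduction}

This paper presents the \emph{forest chain} algorithm for systems of linear equations. The fastest solver for connection Laplacians that we know of is the sparsified multigrid algorithm of Kyng, Lee, Peng, Sachdeva and Spielman \cite{KLPSS}. We improve on it in two ways.
\begin{enumerate}
\item The work is linear and the depth is polylogarithmic. For a matrix with $n$ block rows and $m$ nonzero blocks, \cite[Theorem 1.2]{KLPSS} spends $O(m\log n+n\log^{2+o(1)}n)$ work and $n^{o(1)}$ depth to build a solver, and $O((m+n\log^{1+o(1)}n)\log(1/\epsilon))$ work to apply it. We spend $O(m\log(1/\epsilon))$ work in total.
\item The matrix does not have to be diagonally dominant. We allow an edge to stretch a vector as well as rotate it. In the scalar case this covers all matrices $B^*B$ in which $B$ has at most two nonzero entries per row. Such matrices arise in generalized flow problems. The solvers for them in \cite{DS,AJSS} lose logarithmic factors in both the dimension and the conditioning.
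\end{enumerate}

For graph Laplacians, the work begun by Spielman and Teng \cite{ST} and continued in \cite{KMP,CKM} led to the $m(\log\log n)^{O(1)}\log(1/\epsilon)$ time solver of Jambulapati and Sidford \cite{JS}. These solvers are sequential, and they support an edge by paths between its endpoints. That fails for connection Laplacians, where the unitary on an edge can differ from the product of the unitaries on a path. Connection Laplacians have therefore been handled by elimination \cite{KLPSS,KS}. Parallel Laplacian solvers of polylogarithmic depth \cite{PS,SZ,BZ} are also algebraic or based on elimination. All of these use spectral sparsifiers or matrix concentration, and they pay logarithmic factors for it.

We go back to paths and repair their defect. An edge differs from a path by a term that lives at a single vertex. The terms at one vertex span a space of constant dimension, so a constant number of edges can stand in for all of them. To avoid logarithmic factors, we only ask that our preconditioner be bounded by the matrix \emph{in expectation, for each fixed vector}. It may then contain very heavy edges, provided that each is unlikely. With this freedom we can discard all but a small fraction of the edges at constant expected stretch.

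Several ingredients come from earlier work. Preconditioning in expectation is due to Cohen et al.\ \cite{CKM}. Scaling up one tree along a whole chain is from \cite{KMP}, and preconditioning by a forest plus a few edges of low stretch is central to \cite{JS}. Our clusters come from the partitions of \cite{CKR,FRT}, localized as in Lee and Naor \cite{LN}. We control congestion by multiplicative weights, following R\"acke \cite{R} and M\k{a}dry \cite{M}. Learning a forest from a uniform sample of edges is in the spirit of \cite{KKT,CLM}. The bottom of our recursion uses the Schur complement chains of \cite{KLPSS}, with the random walk sampling of \cite{DGGP,SZ}.

\subsection{Connection Laplacians and Gain Laplacians}

Fix a block size $r$. Vectors assign an element of $\CC^r$ to each vertex. Call an $r\times r$ matrix \emph{conformal} if it is a positive multiple of a unitary matrix. Products and inverses of conformal matrices are conformal, and the operator norm is multiplicative on them.

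\begin{definition}
A \emph{gain graph} $G$ is a multigraph in which each edge $e=(u,v)$, $u\ne v$, carries two conformal matrices $B_{e,u}$ and $B_{e,v}$. We write
\[
B_ex=B_{e,u}x_u+B_{e,v}x_v,\qquad L_G=\sum_eB_e^*B_e,\qquad \en_G(x)=\sum_e\norm{B_ex}^2 .
\]
A \emph{gain Laplacian} is a matrix $M=X+L_G$ with $X$ block diagonal and positive semidefinite. It is presented by $X$ and $G$. Its \emph{size} is the number of vertices plus the number of edges.
\end{definition}

A connection Laplacian is the case in which $X=0$ and $\norm{B_{e,u}}=\norm{B_{e,v}}$ for every edge. A Hermitian block matrix is \emph{block diagonally dominant} (bDD) if $M_{uu}\succeq I\cdot\sum_{v\neq u}\norm{M_{uv}}$ for all $u$. A bDD matrix with $m$ nonzero blocks can be written as a gain Laplacian of size $O(m)$ in linear work and logarithmic depth \cite[Lemma B.5]{KLPSS}. For $r=1$, every nonzero complex number is conformal.

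We write $\norm{x}_M=(x^*Mx)^{1/2}$ and treat $r$ as a constant. Our main result is the following.

\begin{theorem}[Linear work]\label{thm:main}
There are an absolute constant $c$ and a randomized algorithm with the following property. Given a gain Laplacian $M$ of size $m$, a vector $b=Mx$ and $0<\epsilon\le1/2$, it returns $\tilde x$ with
\[
\E\norm{\tilde x-x}_M^2\le\epsilon^2\norm{x}_M^2 .
\]
Its expected work is $O(m\log(1/\epsilon))$ and its expected depth is $O(\log^cm\log(1/\epsilon))$. In particular, this holds for connection Laplacians and bDD matrices with $m$ nonzero blocks.
\end{theorem}

By Markov's inequality, $O(m\log(1/(\epsilon p)))$ work gives relative error at most $\epsilon$ with probability $1-p$. One can also ask for a single operator that serves every right-hand side.

\begin{corollary}\label{cor:all}
With probability $1-1/m$ one obtains a linear operator $Z$ such that $\norm{ZMx-x}_M\le\epsilon\norm{x}_M$ for all $x$. It can be built and applied in expected work $O(m\log(m/\epsilon))$ and expected depth $O(\log^cm\log(m/\epsilon))$.
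\end{corollary}

Some restriction on the blocks is to be expected. With arbitrary $2\times2$ blocks the problem is as hard as solving general sparse systems \cite{KZ}.

Our constants and the exponent $c$ are large. Once the solver of \cite{KLPSS} has been built, its depth per solve, $O(\log^2n\log\log n\log(1/\epsilon))$, is smaller than ours. Section 2 collects notation, Section 3 states the lemmas and derives the results from them, and the appendices prove the lemmas.

\section{Background}

We count exact arithmetic operations on a randomized CRCW PRAM and do not study rounding errors. Square roots, logarithms, floors, random reals and eigendecompositions of $r\times r$ matrices have constant cost. We use prefix sums, grouping by keys \cite{GSSB}, spanning forests \cite{HZ}, tree contraction \cite{MR} and lowest common ancestors \cite{SV}. Each takes expected linear work and polylogarithmic depth. In asymptotic bounds, logarithms are at least $1$.

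We write $A\approx_\epsilon B$ if $\mathrm e^{-\epsilon}B\preceq A\preceq\mathrm e^{\epsilon}B$. We need four known facts.

\begin{fact}[{\cite[Theorem 8.3.23]{V}}]\label{f:vc}
Consider a family of subsets of a finite set, with VC dimension at most $D\ge1$, and draw $s$ independent uniform elements. The largest difference between the density of a member of the family and its frequency in the sample has expectation $O(\sqrt{D/s})$.
\end{fact}

\begin{fact}[\cite{W}]\label{f:warren}
Any $s\ge D$ real polynomials of degree at most $2$ in $D$ variables have at most $(O(s/D))^D$ sign patterns.
\end{fact}

\begin{fact}[\cite{T}]\label{f:chernoff}
Let $A'\succeq0$, let the $Y_i$ be independent, and let $A=A'+\sum_i\E Y_i$ be positive definite of dimension $O(N)$. Suppose $0\preceq Y_i\preceq\delta A$, with $\delta\log N$ sufficiently small. Then $A'+\sum_iY_i\approx_{O(\sqrt{\delta\log N})}A$ with probability $1-N^{-C}$, for any fixed $C$.
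\end{fact}

\begin{fact}[\cite{Meg}]\label{f:lp}
One can maximize a variable subject to $s$ linear inequalities, each in at most two variables, with $s^{O(1)}$ arithmetic operations.
\end{fact}

\paragraph{The ground and loops.}
Our graphs may use an extra vertex $\gr$, the \emph{ground}, at which every vector is zero. It has no row in any matrix and is not counted as a vertex. An edge to the ground only adds a positive semidefinite term to a diagonal block. So does a \emph{loop} at $a$, by which we mean any map $B_ex=hx_a$. Loops appear only where we say so. Identities between the maps $B_e$ hold formally, with $x_\gr$ as a free variable.

\paragraph{Walks.}
For a walk $u_0,e_1,u_1,e_2,\dots$ let $W_0=I$ and $W_s=-W_{s-1}B_{e_s,u_{s-1}}^{-1}B_{e_s,u_s}$. Then
\begin{equation}\label{eq:walk}
x_{u_0}-W_tx_{u_t}=\sum_{s=1}^tW_{s-1}B_{e_s,u_{s-1}}^{-1}B_{e_s}x .
\end{equation}
We denote the norm of the $s$th coefficient by $\lambda_s=\norm{W_{s-1}}/\norm{B_{e_s,u_{s-1}}}$.

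\paragraph{Domination.}
Our algorithms create \emph{copies} of vertices. For a vector $x$ on the original vertices, $\hat x$ gives each copy the value of its original. A random graph $H$ is \emph{dominated} by $G$ if
\[
\E\,\en_H(\hat x)\le\en_G(x)\quad\text{for every }x .
\]
By conditioning, domination is transitive along successive constructions. We will sometimes repeat a construction until an event of probability at least $1/2$ occurs. This at most doubles the expectation of any nonnegative variable.

\paragraph{Stretch.}
A \emph{forest over $G$} is a gain graph that is a rooted forest, and whose nodes are the vertices of $G$, some copies, and the ground. The ground is a root, and every copy has a vertex of $G$ among its descendants.

Let $T$ be such a forest. Suppose that the ends of $e=(u,v)$ lie in one tree of $T$, with lowest common ancestor $a$. Applying \eqref{eq:walk} to the paths from $u$ and $v$ to $a$ gives the unique expansion
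\begin{equation}\label{eq:str}
B_ez=h_ez_a+\sum_fC_{e,f}B_fz ,
\end{equation}
where $f$ runs over those two paths. We call $h_e$ the \emph{holonomy} of $e$ and $a$ its \emph{base}. The \emph{stretch} of $e$ is $\str_T(e)=\sum_f\norm{C_{e,f}}$. It is infinite if $u$ and $v$ lie in different trees.

\section{Overview of the algorithm}

We first shrink the number of vertices, which makes the graph dense. We then discard most edges of the dense graph. Repeating these two steps yields a chain of graphs of geometrically decreasing size. The solver moves along this chain and multiplies by random samples of its edges.

\subsection{Contracting a Graph}

The first step divides the number of vertices by $K$ and stretches edges by only a power of $\log K$.

\begin{lemma}[\textsc{Contract}]\label{lem:contract}
Let $G$ have $m$ edges and $n$ vertices, none isolated, and let $K\ge10$ be an integer. In expected work $K^{O(1)}m$ and depth $(K\log m)^{O(1)}$ we can compute a forest $F$ over $G$, with at most $3n$ nodes and height at most $K^2$. For each edge $e=(u,v)$ we also get a number $t_e$ and an \emph{image} $e'$. If $u$ and $v$ lie in one tree, $e'$ is a loop at their lowest common ancestor. Otherwise it is an edge between their roots. The following hold.
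\begin{enumerate}
\item[(a)] The forest together with all the images is dominated by $G$.
\item[(b)] Let $P_e$ consist of the forest edges from $u$ and $v$ up to the ends of $e'$. Then
\[
B_e=t_eB_{e'}+\sum_{f\in P_e}C_{e,f}B_f,\qquad \sum_{f\in P_e}\norm{C_{e,f}}\le7t_e,\qquad \E t_e^2=O(\log^5K).
\]
\item[(c)] The images that are not loops form a graph, the \emph{core}, whose expected number of vertices is at most $14m/K$.
\end{enumerate}
\end{lemma}

The proof, in Appendix \ref{app:contract}, chooses about $m/K$ landmarks and rescales each vertex by its distance to them. After rescaling, short edges have gain close to $1$ and small balls have at most $K^2$ vertices. So the logarithms in the usual partitioning bounds are logarithms of $K$.

\subsection{Forests for Dense Graphs}

In a dense graph we can make the stretch of most edges much smaller than $1$.

\begin{lemma}[\textsc{DenseForest}]\label{lem:dense}
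Let $\delta$ be below a sufficiently small constant. Let $G$ have at most $m$ edges and at most $\delta^6m$ vertices. In expected work $\delta^{-O(1)}m$ and depth $(\delta^{-1}\log m)^{O(1)}$ we can compute a forest $T$ over $G$ that has $O(\delta^6m)$ nodes and is dominated by $G$. The expected number of edges with $\str_T(e)>\delta$ is $O(\delta m)$.
\end{lemma}

The algorithm samples edges uniformly, scales them up, contracts the sample and recurses on the core. Sampling gains a power of $1/\delta$, while contraction loses a power of $\log(1/\delta)$. The edges outside the sample behave like those inside it, because the sets of edges of small stretch have VC dimension linear in the number of vertices. The details are in Appendix \ref{app:dense}.

\subsection{Discarding Edges}

Small stretch says nothing about the holonomy in \eqref{eq:str}. To control it, we keep at most $r$ edges for each base. This gives the basic step of the chain, proved in Appendix \ref{app:chain}.

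\begin{lemma}[\textsc{Reduce}]\label{lem:reduce}
Fix a sufficiently small $\eta>0$, and let $G$ have $m$ edges. In expected work $O(m)$ and depth $\log^{O(1)}m$ we can compute graphs $H$ and $G^+$ and a nonnegative matrix $Q$ with the following properties.
\begin{enumerate}
\item[(a)] $H$ consists of at most $m$ loops and a forest over $G$ of constant height with $O(m)$ edges. The graph $G^+$ has at most $\eta m$ edges. Each of its vertices is a root of that forest, or is a new copy connected in $G^+$ to such a root.
\item[(b)] $H\cup G^+$ is dominated by $G$.
\item[(c)] For every edge $e$ of $G$ and every $z$, we have $\norm{B_ez}\le\sum_{f\in H\cup G^+}Q_{e,f}\norm{B_fz}$. Moreover
\[
\E\Big(\sum_fQ_{e,f}\Big)^2\le\sigma,\qquad\text{where }1\le\sigma=O(r^4\log^5(r/\eta))
\]
with an absolute implied constant.
\end{enumerate}
The matrix $Q$ is given implicitly, and we can multiply by it within the same work and depth.
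\end{lemma}

\subsection{Forest Chains}

Let $M=X+L_G$ be positive definite, of size $m$ and with vertex set $V$. Set $G_0=G$ and $(H_i,G_{i+1})=\textsc{Reduce}(G_i)$, until no edge remains. Let $\kappa=8\sigma/\eta$. For an edge $e$ of $G_i$ let $\omega_{j,e}=2^{-i}\kappa^{-\max(j-i,0)}$. On the set of all vertices and copies, define
\[
A_\infty=X+\sum_iL_{H_i},\qquad N_j=\sum_i\sum_{e\in G_i}\omega_{j,e}B_e^*B_e,\qquad A_j=A_\infty+N_j .
\]
Clearly $A_{j+1}\preceq A_j\preceq\kappa A_{j+1}$. We call this sequence a \emph{forest chain}.

\begin{lemma}\label{lem:chain}
In expected work $O(m)$ and depth $\log^{O(1)}m$ we can compute a forest chain, and a positive integer $\pi_e$ for each edge of each $G_i$, such that:
\begin{enumerate}
\item[(a)] $\norm{z}_{A_0}\ge\norm{z_V}_M$ for all $z$, and $\E\norm{\hat x}_{A_0}^2\le6\norm{x}_M^2$ for every $x$;
\item[(b)] $\Pi:=\sum_e\pi_e\le32m$, and $\omega_{j,e}B_e^*B_e\preceq(2\eta)^j\pi_eA_j$ for all $j$ and $e$;
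\item[(c)] $A_\infty$ is positive definite, and its off-diagonal blocks form a rooted forest with $O(m)$ nodes and height $O(\log m)$. For every $j$, any $s$ nodes have $O((j+1)s+\eta^jm)$ ancestors in total.
\end{enumerate}
\end{lemma}

By (b), about $(2\eta)^jm$ sampled edges suffice to multiply a vector by $N_j$ approximately. Chebyshev iteration solves a system in $A_j$ by solving $O(\sqrt\kappa\log\kappa)$ systems in $A_{j+1}$. That number is roughly $\eta^{-1/2}$, so the total work per level falls geometrically. By (c), a recursive call needs to visit only the ancestors of the edges that it samples.

\subsection{The Bottom of the Recursion}

To keep the depth small, we stop after $O(\log\log m)$ levels. The problem has by then shrunk by a large power of $\log m$, and we can afford a slower solver. Appendix \ref{app:bottom} provides one.

\begin{lemma}\label{lem:bottom}
Let $M'$ be a positive definite gain Laplacian of size $m'\le N$. With probability $1-N^{-3}$ we can construct a Hermitian operator $Z'\approx_{1/50}(M')^{-1}$. Constructing it and applying it take expected work $m'\log^{O(1)}N$ and depth $\log^{O(1)}N$.
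\end{lemma}

Appendix \ref{app:solve} combines this with the recursion just described.

\begin{lemma}\label{lem:solve}
Let $\eta$ be a sufficiently small constant multiple of $r^{-9}$, and let $m$ exceed a sufficiently large constant. Given a forest chain, we can draw and apply a random linear operator $Z$ in expected work $O(m)$ and depth $\log^{O(1)}m$. There is an event $\mathcal B$ of probability at least $1-m^{-2}$ such that, for every $g$,
\[
\E\Big[\norm{Zg-A_0^{-1}g}_{A_0}^2\ \Big|\ \mathcal B\Big]\le\tfrac1{16}\,g^*A_0^{-1}g .
\]
\end{lemma}

\subsection{The Main Algorithm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Appendix \ref{app:singular} lets us assume that $M$ is positive definite. Systems of constant size are solved directly. Otherwise start from $\tilde x=0$ and repeat the following round $O(\log(1/\epsilon))$ times.
\begin{enumerate}
\item Build a new forest chain and draw $Z$.
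\item Let $g=b-M\tilde x$, extended by zeros to the copies, and let $y=Zg$.
\item Replace $\tilde x$ by $\tilde x+y_V$ if this decreases $\tilde x^*M\tilde x-2\operatorname{Re}b^*\tilde x$.
\end{enumerate}
The objective in step 3 equals $\norm{x-\tilde x}_M^2$ up to an additive constant, so the error never increases. Let $\xi=x-\tilde x$ at the start of a round. By Lemma \ref{lem:chain}(a),
\[
\norm{\xi-y_V}_M^2\le\norm{\xi}_M^2-2\operatorname{Re}g^*y+\norm{y}_{A_0}^2
=\norm{\xi}_M^2-g^*A_0^{-1}g+\norm{y-A_0^{-1}g}_{A_0}^2 .
\]
Conditioned on the chain and on $\mathcal B$, the expectation of this is at most $\norm{\xi}_M^2-\frac{15}{16}g^*A_0^{-1}g$.

For every $w$ we have $g^*A_0^{-1}g\ge2\operatorname{Re}g^*w-\norm{w}_{A_0}^2$. Take $w=\hat\xi/6$ and average over the chain. Lemma \ref{lem:chain}(a) gives
\[
\E\,g^*A_0^{-1}g\ge\tfrac13\norm{\xi}_M^2-\tfrac16\norm{\xi}_M^2=\tfrac16\norm{\xi}_M^2 .
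\]
So a round multiplies the expected squared error by at most $1-\frac5{32}(1-m^{-2})\le\frac78$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Run $t=O(\log m)$ rounds without the test in step 3. The error is then a linear function $Rx$ of $x$. The calculation above shows that $\E[\norm{Rx}_M^2\mathbf 1_{\mathcal B'}]\le(27/32)^t\norm{x}_M^2$, where $\mathcal B'$ is the event that $\mathcal B$ holds in every round. Sum this over an $M$-orthonormal basis and apply Markov's inequality. With probability $1-1/m$, the operator $R$ has $M$-norm at most $1/m$. Now apply the same operator to the residual $\lceil\log(1/\epsilon)/\log m\rceil$ times.
\end{proof}

\section{Summary}

Systems in connection Laplacians, in bDD matrices and in general gain Laplacians can be solved with linear work and polylogarithmic depth. Three ideas make this possible. Domination in expectation lets a forest support a dense graph with stretch below $1$. A few representative edges account for all the holonomy at a vertex. Rescaling by the distance to landmarks makes arbitrary gains look nearly unitary at small scales.

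Our linear bound applies to each right-hand side separately, and Corollary \ref{cor:all} costs $m\log m$ work even at constant accuracy. We do not know whether the linear-sized approximate inverses of \cite[Theorem 1.3]{KLPSS} can be computed in linear time.

\begin{thebibliography}{99}\small
\bibitem{AJSS} A. Ahmadinejad, A. Jambulapati, A. Saberi, A. Sidford. Perron--Frobenius theory in nearly linear time. SODA 2019.
\bibitem{AK} B. Awerbuch, R. Kleinberg. Online linear optimization and adaptive routing. JCSS 74, 2008.
\bibitem{BZ} Y. Baumann, G. Z\"ocklein. Parallel spectral graph sparsification via low diameter decompositions. arXiv:2607.25059, 2026.
\bibitem{CKR} G. Calinescu, H. Karloff, Y. Rabani. Approximation algorithms for the 0-extension problem. SODA 2001.
\bibitem{CKM} M. Cohen, R. Kyng, G. Miller, J. Pachocki, R. Peng, A. Rao, S. Xu. Solving SDD linear systems in nearly $m\log^{1/2}n$ time. STOC 2014.
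\bibitem{CLM} M. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng, A. Sidford. Uniform sampling for matrix approximation. ITCS 2015.
\bibitem{DS} S. Daitch, D. Spielman. Faster approximate lossy generalized flow via interior point algorithms. STOC 2008.
\bibitem{DGGP} D. Durfee, Y. Gao, G. Goranci, R. Peng. Fully dynamic spectral vertex sparsifiers and applications. STOC 2019.
\bibitem{FRT} J. Fakcharoenphol, S. Rao, K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. STOC 2003.
\bibitem{GYY} R. Graham, A. Yao, F. Yao. Information bounds are weak in the shortest distance problem. JACM 27, 1980.
\bibitem{GSSB} Y. Gu, J. Shun, Y. Sun, G. Blelloch. A top-down parallel semisort. SPAA 2015.
\bibitem{HZ} S. Halperin, U. Zwick. Optimal randomized EREW PRAM algorithms for finding spanning forests. J. Algorithms 39, 2001.
\bibitem{JS} A. Jambulapati, A. Sidford. Ultrasparse ultrasparsifiers and faster Laplacian system solvers. SODA 2021.
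\bibitem{KKT} D. Karger, P. Klein, R. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. JACM 42, 1995.
\bibitem{K} I. Koutis. Simple parallel and distributed algorithms for spectral graph sparsification. SPAA 2014.
\bibitem{KMP} I. Koutis, G. Miller, R. Peng. A nearly-$m\log n$ time solver for SDD linear systems. FOCS 2011.
\bibitem{KLPSS} R. Kyng, Y. T. Lee, R. Peng, S. Sachdeva, D. Spielman. Sparsified Cholesky and multigrid solvers for connection Laplacians. STOC 2016; arXiv:1512.01892.
\bibitem{KS} R. Kyng, S. Sachdeva. Approximate Gaussian elimination for Laplacians: fast, sparse, and simple. FOCS 2016.
\bibitem{KZ} R. Kyng, P. Zhang. Hardness results for structured linear systems. FOCS 2017.
\bibitem{LN} J. Lee, A. Naor. Extending Lipschitz functions via random metric partitions. Invent. Math. 160, 2005.
\bibitem{M} A. M\k{a}dry. Fast approximation algorithms for cut-based problems in undirected graphs. FOCS 2010.
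\bibitem{Meg} N. Megiddo. Towards a genuinely polynomial algorithm for linear programming. SIAM J. Comput. 12, 1983.
\bibitem{MR} G. Miller, J. Reif. Parallel tree contraction and its application. FOCS 1985.
\bibitem{PS} R. Peng, D. Spielman. An efficient parallel solver for SDD linear systems. STOC 2014.
\bibitem{R} H. R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
\bibitem{SZ} S. Sachdeva, Y. Zhao. A simple and efficient parallel Laplacian solver. SPAA 2023.
\bibitem{SV} B. Schieber, U. Vishkin. On finding lowest common ancestors: simplification and parallelization. SIAM J. Comput. 17, 1988.
\bibitem{ST} D. Spielman, S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. SIAM J. Matrix Anal. Appl. 35, 2014.
\bibitem{T} J. Tropp. User-friendly tail bounds for sums of random matrices. Found. Comput. Math. 12, 2012.
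\bibitem{V} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem{W} H. Warren. Lower bounds for approximation by nonlinear manifolds. Trans. AMS 133, 1968.
\end{thebibliography}

\appendix

\section{Singular Matrices}\label{app:singular}

We may treat each component of $G$ separately. Choose a spanning tree with root $a$. A vector on which every tree edge vanishes has the form $Wx_a$, and tree contraction computes the block column $W$. The kernel of $M$ is therefore $\{Wy:y\in\ker(W^*MW)\}$.

Let $M'$ be $M$ with the orthogonal projection $P$ onto $\ker(W^*MW)$ added to the diagonal block at $a$. Then $M'$ is a positive definite gain Laplacian. The system $Mx=b$ has a solution with $Px_a=0$. This solution satisfies $M'x=b$ and $\norm{x}_{M'}=\norm{x}_M$. Since $M\preceq M'$, it suffices to solve the system in $M'$.

\section{Contraction}\label{app:contract}

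In this section we prove Lemma \ref{lem:contract}. Let $k=K^2$, and note that $n\le2m$. In the first three subsections each edge has a given \emph{cost} $c_e\in[1,6K]$, and we put $\ell_e=\sqrt{c_e}$. The last subsection chooses the costs.

\subsection{Landmarks}

The \emph{length} of a walk is $\sum_s\lambda_s\ell_{e_s}$, with $\lambda_s$ as in \eqref{eq:walk}. Let $S$ be a set of vertices and $u\in S$. An \emph{escape} from $S$ is a walk from $u$ that either ends at its first vertex outside $S$ or stays in $S$ forever. Let $D_S(u)$ be the infimum of the lengths of escapes, and let $D_S=0$ outside $S$. Then
\begin{equation}\label{eq:bellman}
D_S(u)=\min_{e=(u,v)}\frac{\ell_e+\norm{B_{e,v}}D_S(v)}{\norm{B_{e,u}}}\qquad(u\in S).
\end{equation}
Following minimizing edges gives a shortest escape.

An infinite walk of finite length has $W_t\to0$. Hence $D_S(u)$ is the largest value of $p_u$ over the $p\ge0$ that vanish outside $S$ and satisfy $\big|\norm{B_{e,u}}p_u-\norm{B_{e,v}}p_v\big|\le\ell_e$ on every edge. By Fact \ref{f:lp}, we can compute $D_S$ in time polynomial in the number of edges that touch $S$.

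Let $R_0$ contain the ground, the vertices with more than $K$ edges, and the ends of the edges of cost more than $K$. Let $R_1$ contain each vertex independently with probability $1/K$. Every other vertex $u$ grows a set $S_u$, starting from $\{u\}$. It computes a shortest escape from $S_u$, breaking ties by a fixed rule, and acts as follows.
\begin{enumerate}
\item If the escape is an infinite walk of finite length, or ends in $R_0\cup R_1$, it stops.
\item If the escape ends at another vertex and $|S_u|<k$, it adds that vertex to $S_u$ and continues. If instead $|S_u|=k$, it puts $u$ in $R_2$ and stops.
\item If no escape has finite length, then $S_u$ is a whole component, and all its vertices reach this case. The first vertex of the component is put in $R_3$.
\end{enumerate}
The order in which vertices are added does not depend on $R_1$. So $\Pr[u\in R_2]\le(1-1/K)^k\le1/K$.

The \emph{landmarks} are $R=R_0\cup R_1\cup R_2\cup R_3$. Let $D=D_{V\setminus R}$.

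\begin{claim}\label{c:local}
For $u\notin R$ we have $0<D(u)<\infty$. Every walk from $u$ of length less than $D(u)$ stays in $S_u\setminus R$, and $D(u)=D_{S_u\setminus R}(u)$.
\end{claim}
\begin{proof}
In case 1, the last escape found has a prefix that is an escape from $V\setminus R$. So $D(u)\le D_{S_u}(u)<\infty$. In case 3, the component contains a landmark, so $D(u)<\infty=D_{S_u}(u)$. In both cases a walk shorter than $D(u)$ can neither leave $S_u$ nor reach $R$. It follows that $D_{S_u\setminus R}(u)\ge D(u)$. The reverse inequality holds because $S_u\setminus R\subseteq V\setminus R$.
\end{proof}

Each $u\notin R$ fixes a minimizing edge in \eqref{eq:bellman} for $D$. Following these edges from $u$ gives its \emph{exit walk}. This walk either ends at a landmark or repeats a cycle forever. Its prefix up to a vertex $u_t\notin R$ has length $D(u)-\norm{W_t}D(u_t)<D(u)$. So it visits at most $k$ distinct non-landmarks.

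Call a non-landmark a \emph{stop} if it lies on more than $K^3$ exit walks. There are at most $nk/K^3=n/K$ stops.

\subsection{Clusters}

For an edge $e=(u,v)$ let $\alpha_{e,u}=\norm{B_{e,u}}D(u)$, and define
\[
d_e=\frac{\ell_e}{\max(\alpha_{e,u},\alpha_{e,v})}\in(0,\infty].
\]
Let $d$ also denote the resulting shortest path metric. By \eqref{eq:bellman}, $|\alpha_{e,u}-\alpha_{e,v}|\le\ell_e$. In particular $d_e\ge1$ if $e$ touches a landmark.

\begin{claim}\label{c:metric}
A walk from $u\notin R$ to $u_t$ of $d$-length $\theta\le1/4$ satisfies $\norm{W_t}D(u_t)\le\frac43D(u)$ and has length at most $\frac43\theta D(u)$. Hence it stays in $S_u\setminus R$.
\end{claim}
\begin{proof}
We have $\norm{W_t}D(u_t)/D(u)=\prod_{s\le t}\alpha_{e_s,u_s}/\alpha_{e_s,u_{s-1}}$. The $s$th factor is at most $1/(1-d_{e_s})$, and $\prod_s(1-d_{e_s})\ge3/4$. Similarly,
\[
\frac{\lambda_s\ell_{e_s}}{D(u)}=\frac{\norm{W_{s-1}}D(u_{s-1})}{D(u)}\cdot\frac{\ell_{e_s}}{\alpha_{e_s,u_{s-1}}}\le d_{e_s}\prod_{j\le s}\frac1{1-d_{e_j}}\le\frac43d_{e_s}.\qedhere
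\]
\end{proof}

For $i\ge0$ let $\rho_i=2^{-i}/64$. Let $d^{(i)}$ be the shortest path pseudometric on the non-landmarks in which edges with $d_e\le\rho_i/k$ count as zero. Then
\begin{equation}\label{eq:round}
d^{(i)}(u,v)\le4\rho_i\quad\Longrightarrow\quad d(u,v)\le5\rho_i .
\end{equation}
To see this, take a simple path of $d^{(i)}$-length at most $4\rho_i$. Each prefix with at most $k$ edges has $d$-length at most $5\rho_i$, so it stays in $S_u$. As $|S_u|\le k$, the whole path has fewer than $k$ edges.

Choose a uniform $\beta\in[1,2]$ and a uniformly random order of the vertices. The \emph{center} of $u\notin R$ at level $i$ is the first vertex within $d^{(i)}$-distance $\beta\rho_i$ of $u$. A \emph{cluster} at level $i$ is a class of non-landmarks with the same centers at levels $0,\dots,i$. By \eqref{eq:round} it has diameter at most $5\rho_i$, and so it has at most $k$ vertices. For large $i$ all clusters are singletons.

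We now build the forest. Its nodes are the landmarks, the distinct clusters, and copies of the stops as needed. Each cluster $S$ is a copy of a fixed member $p(S)$, except that a singleton is the vertex itself. Let $i(S)$ be the first level at which $S$ is a cluster. The edge $f$ from $S$ to its parent comes with a walk from $p(S)$.
\begin{itemize}
\item If $i(S)>0$, the parent is the cluster $S'$ at level $i(S)-1$ that contains $S$. The walk is a $d$-shortest path to $p(S')$. Its $d$-length is at most $10\rho_{i(S)}$.
\item If $i(S)=0$, the walk is the exit walk of $p(S)$, cut off at its first stop or landmark. The parent is that landmark, or the copy of that stop. If the walk never meets either one, the parent is the ground.
\end{itemize}
This forest has at most $3n$ nodes and height at most $k$.

Let $W$ be the matrix $W_t$ at the end of the walk of $f$, and let $W=I$ if the walk is infinite. Put
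\[
\nabla_fz=\frac{z_S-Wz_{\mathrm{parent}}}{D(p(S))},\qquad\delta_f=2^{-i(S)} .
\]
The walk has length at most $\delta_fD(p(S))$, by Claim \ref{c:metric} in the first case and by definition in the second. We apply \eqref{eq:walk}, letting $t\to\infty$ for an infinite walk. This gives numbers $n_{f,g}\ge0$, supported on the edges $g$ of the walk, with
\begin{equation}\label{eq:n}
\norm{\nabla_f\hat x}\le\sum_gn_{f,g}\norm{B_gx},\qquad\sum_gn_{f,g}\ell_g\le\delta_f .
\end{equation}

For $e=(u,v)$, the set $P_e$ consists of the edges above the clusters that contain exactly one of $u$ and $v$. Define
\[
s_e=1+\frac2{d_e}\sum_{f\in P_e}\delta_f .
\]

\begin{claim}\label{c:cut}
We always have $s_e=O(K^2)$. There is a $\sigma_0=O(\log^2K)$, at least $1$, such that $\E s_e\le\sigma_0$.
\end{claim}
\begin{proof}
If $e$ touches a landmark, then $d_e\ge1$ and $s_e\le5$. Otherwise let $i(e)$ be the first level at which $u$ and $v$ have different centers. Then $s_e\le1+512\rho_{i(e)}/d_e$. Also $\rho_{i(e)}<kd_e$, since $d^{(i(e))}(u,v)>0$. This proves the first bound.

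The second is the argument of \cite{CKR}. At level $i$, at most $2k$ vertices can be the center of $u$ or $v$. Sort them by their $d^{(i)}$-distance to $\{u,v\}$. If the centers differ, then the first vertex in the union of the two balls lies in only one of them. For the $t$th vertex to play this role, $\beta\rho_i$ must fall between its distances to $u$ and $v$, and it must come first among the nearest $t$. This has probability at most $d_e/(t\rho_i)$. So the centers differ with probability $O(d_e\log K/\rho_i)$. Summing over the $O(\log K)$ levels with $d_e<\rho_i<kd_e$ gives $\E\rho_{i(e)}=O(d_e\log^2K)$.
\end{proof}

\subsection{Weights}

Substitute $z_S=Wz_{\mathrm{parent}}+D(p(S))\nabla_fz$ along the two paths of $P_e$. This gives
\begin{equation}\label{eq:image}
B_e=\tilde B_e+\sum_{f\in P_e}C'_{e,f}\nabla_f ,
\end{equation}
where $\tilde B_e$ is a loop at the lowest common ancestor or an edge between the two roots. The walks that lead from $u$ up to any cluster containing it have total $d$-length at most $10\rho_0<1/4$. So Claim \ref{c:metric} gives $\norm{C'_{e,f}}\le\frac43\max(\alpha_{e,u},\alpha_{e,v})\le2\ell_e/d_e$. Define
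\[
\nu_{e,g}=\mathbf 1_{g=e}+\frac{2\ell_e}{d_e}\sum_{f\in P_e}n_{f,g},\qquad
w_f=\sum_{e:\,f\in P_e}\frac{2\ell_e^2}{d_e\delta_f},\qquad
Y_g=\sum_e\nu_{e,g}\frac{\ell_e}{\ell_g}.
\]
A forest edge with $w_f=0$ lies in no $P_e$. We delete it, along with any root copy left childless.

\begin{claim}\label{c:load}
The following hold.
\begin{enumerate}
\item[(i)] $\sum_e\|\tilde B_e\hat x\|^2/s_e+\sum_fw_f\norm{\nabla_f\hat x}^2\le2\sum_gY_g\norm{B_gx}^2$.
\item[(ii)] $\E\sum_gc_gY_g\le\sigma_0\sum_gc_g$.
\item[(iii)] $Y_g=O(K^9)$ always, and $Y_g=1$ if $c_g>K$.
\end{enumerate}
\end{claim}
\begin{proof}
By \eqref{eq:n} and \eqref{eq:image}, we have $\|\tilde B_e\hat x\|\le\sum_g\nu_{e,g}\norm{B_gx}$ and $\sum_g\nu_{e,g}\ell_g\le s_e\ell_e$. The Cauchy--Schwarz inequality gives
\[
\frac{\|\tilde B_e\hat x\|^2}{s_e}\le\ell_e\sum_g\nu_{e,g}\frac{\norm{B_gx}^2}{\ell_g},\qquad
\norm{\nabla_f\hat x}^2\le\delta_f\sum_gn_{f,g}\frac{\norm{B_gx}^2}{\ell_g}.
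\]
So each of the two sums in (i) is at most $\sum_gY_g\norm{B_gx}^2$. Next,
\[
\sum_gc_gY_g=\sum_e\ell_e\sum_g\nu_{e,g}\ell_g\le\sum_ec_es_e ,
\]
and (ii) follows from Claim \ref{c:cut}.

For (iii), each edge $e$ contributes at most $s_ec_e/c_g=O(K^3)$ to $Y_g$. We count the edges $e\neq g$ that contribute. If $g$ is on a $d$-shortest path used by $P_e$, then an end of $e$ is within distance $10\rho_0$ of an end $w$ of $g$, and so lies in $S_w$. There are $O(K^3)$ such edges. If $g$ is on an exit walk used by $P_e$, then $g$ is the chosen edge of one of its ends, and that end is not a stop. This allows at most $2K^3$ clusters at level $0$, each touched by at most $K^3$ edges. So $O(K^6)$ edges contribute in all.

Finally, if $c_g>K$ then both ends of $g$ are landmarks. No walk uses $g$, and $Y_g=\nu_{g,g}=1$.
\end{proof}

The whole construction takes $K^{O(1)}$ work per edge, apart from grouping by keys. Every search is confined to a set $S_u$ of at most $k$ vertices of degree at most $K$. The sums along an infinite exit walk are geometric series. The ball that defines a center of $u$ can change only at levels where $\rho_i$ is within a factor $4k$ of some $d_e$ with $e$ touching $S_u$. So only $K^{O(1)}$ levels need to be examined for each vertex.

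\subsection{Choosing the Costs}

Let $L=O(K^9)$ be an integer upper bound on $Y_g$. Start with all costs equal to $1$ and run the construction $L$ times, with fresh randomness each time. After each run, multiply $c_g$ by $1+Y_g/(L\sigma_0)$.

Each factor is at most $2$, and it is at most $1+1/L$ once $c_g>K$. So costs stay below $2\mathrm eK<6K$, as we assumed. Since $\ln(1+t)\ge t/2$ on $[0,1]$, the average of $Y_g$ over the runs is at most $2\sigma_0\ln(6K)$, for every $g$.

Let $\Lambda=4\sigma_0\ln(6K)$. We output a uniformly random run, with
\[
t_e=\sqrt{\Lambda s_e},\qquad B_{e'}=\tilde B_e/t_e,\qquad B_f=\sqrt{w_f/\Lambda}\;\nabla_f .
\]
Part (a) of Lemma \ref{lem:contract} now follows from Claim \ref{c:load}(i).

For (b), we have $\E t_e^2\le\Lambda\sigma_0=O(\log^5K)$. The coefficient of $B_f$ in \eqref{eq:image} has norm at most $\sqrt{2\Lambda\delta_f/d_e}$. The $\delta_f$ at least double along each of the two paths of $P_e$. So $\sum_f\sqrt{\delta_f}\le7(\sum_f\delta_f)^{1/2}$, and the norms sum to at most $7t_e$.

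For (c), Claim \ref{c:load}(ii) shows that the expected total cost is at most $(1+1/L)^Lm\le3m$ in every run. So $R_0$ has at most $2m/K+6m/K$ vertices in expectation. Each of $R_1$, $R_2$ and the set of stops has at most $2m/K$ in expectation. A component that has a landmark in $R_3$ has no stop and no infinite exit walk. It becomes a single tree and contributes nothing to the core. This proves Lemma \ref{lem:contract}. \qed

\section{Forests for Dense Graphs}\label{app:dense}

We first show that a forest cannot overfit a sample that is much larger than the number of vertices.

\begin{lemma}\label{lem:vc}
Let $G$ have $n\ge1$ vertices, and fix $\delta>0$. As $T$ ranges over all forests over $G$, the sets $\{e:\str_T(e)\le\delta\}$ form a family of VC dimension $O(n)$.
\end{lemma}
\begin{proof}
Given $T$, choose positive numbers $\psi_v$ on its nodes so that $\norm{B_{f,v}}\psi_v=\norm{B_{f,w}}\psi_w$ on each forest edge $f=(v,w)$. Give $f$ the reciprocal of this number as its length, and let $H_v$ be the distance from $v$ to its root. Let $e=(u,v)$ have base $a$, and put $\theta_e=H_a$. By \eqref{eq:walk},
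\begin{equation}\label{eq:quad}
\str_T(e)=\norm{B_{e,u}}\psi_u(H_u-\theta_e)+\norm{B_{e,v}}\psi_v(H_v-\theta_e).
\end{equation}

Let $n'=n+1$, to include the ground, and fix $s\ge3n'$ edges of $G$. We count the subsets of them that the family cuts out. Among the edges of finite stretch, take a spanning forest $\Phi$ of maximum $\theta$-weight. There are at most $(\mathrm es/n')^{n'}$ choices of $\Phi$, and $\Phi$ determines which edges have finite stretch.

For such an edge $e$, let $f(e)$ be the lightest edge on the path in $\Phi$ between its ends, with ties broken by a fixed order. Then $\theta_e\le\theta_{f(e)}$, because $\Phi$ has maximum weight. Also $\theta_e\ge\theta_{f(e)}$, because the highest base along the path is a common ancestor of all its vertices. So $\theta_e=\theta_{f(e)}$.

Given $\Phi$, the map $f$ is determined by the sizes of its fibers. This is the counting argument for set maxima, attributed to Fredman in \cite{GYY}. Perturb the weights on $\Phi$ to make them distinct. Then $f$ is the unique minimizer of $\sum_e\theta_{f(e)}$ among the maps that choose an edge on each path. That sum depends only on the fiber sizes, so no other such map has the same ones. Hence there are at most $\binom{s+n'}{n'}$ choices of $f$.

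Given $\Phi$ and $f$, the expressions \eqref{eq:quad} are quadratic polynomials in at most $3n'$ variables: the $\psi_v$ and $H_v$ for vertices of $G$, and the weights on $\Phi$. By Fact \ref{f:warren}, the total number of subsets is at most $(O(s/n'))^{5n'}$. This is less than $2^s$ once $s/n'$ exceeds a constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dense}]
Let $\delta_l=\delta/(l+1)^2$, $m_0=m$ and $m_{l+1}=\lceil\delta_l^4m_l\rceil$. At depth $l$ of the recursion we have a graph with at most $m_l$ edges and at most $\delta_l^6m_l$ vertices. If it has no edges, we return its vertices as a trivial forest. Otherwise $\delta_l^6m_l\ge1$, so $q=m_{l+1}/m_l$ is at most $2\delta_l^4$. We then do the following.
\begin{enumerate}
\item Pad the list of edges to length $m_l$ with dummies. Draw $m_{l+1}$ independent uniform entries and discard the dummies. Multiply each sampled $B_e$ by $q^{-1/2}$.
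\item Apply \textsc{Contract} to the sample with $K=\lceil\delta_{l+1}^{-7}\rceil$, obtaining a forest $F$. Vertices that the sample misses become isolated roots.
\item If the core has more than $\delta_{l+1}^6m_{l+1}$ vertices, return $F$. Otherwise recurse on the core, obtaining $T'$, and return $T=F\cup T'$.
\end{enumerate}
The sample is dominated by the graph. So the output is dominated by the graph too, by induction and Lemma \ref{lem:contract}(a). The $m_l$ decrease geometrically, while $1/\delta_l$ grows polynomially. This gives the bounds on the work, the depth and the number of nodes.

Call an edge at depth $l$ \emph{bad} if its stretch exceeds $\delta_l$. Let $\beta_l$ be the supremum, over inputs at depth $l$, of the expected number of bad edges divided by $m_l$. By Lemma \ref{lem:contract}(c), step 3 gives up with probability at most $14\delta_{l+1}$.

Suppose that it does not give up. Let $e$ be a sampled edge whose image is a loop or is not bad at depth $l+1$. Undoing the scaling, Lemma \ref{lem:contract}(b) gives $\str_T(e)\le8\sqrt q\,t_e$. By Markov's inequality, this quantity exceeds $\delta_l$ with probability $O(\delta_l^2\log^5(1/\delta_l))=O(\delta_l)$. So the expected fraction of the draws that are bad edges is at most $\beta_{l+1}+O(\delta_l)$.

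By Lemma \ref{lem:vc} and Fact \ref{f:vc}, the fraction of bad edges in the whole padded list exceeds this by $O(\sqrt{\delta_l^6m_l/m_{l+1}})=O(\delta_l)$ in expectation. Therefore $\beta_l\le\beta_{l+1}+O(\delta_l)$, and $\beta_0=O(\sum_l\delta_l)=O(\delta)$.
\end{proof}

\section{Constructing Forest Chains}\label{app:chain}

\begin{proof}[Proof of Lemma \ref{lem:reduce}]
Let $\delta$ be a small constant multiple of $\eta/r$. Run \textsc{Contract} with $K=\lceil\delta^{-7}\rceil$, and let $H$ consist of its forest and its loops. If the core has at most $\delta^6m$ vertices, apply \textsc{DenseForest} to the core to get $T$. Call a core edge \emph{good} if its stretch in $T$ is at most $\delta$.

Repeat all this until the core is that small and at most $C\delta m$ of its edges are not good. For a large enough constant $C$, a trial succeeds with probability at least $1/2$. The holonomies and stretches are computed from prefix products and sums along root paths, using \eqref{eq:walk} and \eqref{eq:quad}.

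For each node $a\ne\gr$ of $T$, consider the rows of the holonomies of the good edges with base $a$. Choose at most $r$ of these rows so that every one of the rows is a combination of them with coefficients of modulus at most $2$. This is a barycentric spanner \cite{AK}. To find one, build a basis greedily by volume, and then swap in any row that has a coefficient larger than $2$. The greedy basis has volume within a factor $r!$ of the maximum, and each swap at least doubles the volume. So $O(r\log r)$ rounds suffice. Call the edges that own the chosen rows \emph{representatives}.

Let $G^+$ consist of $T$, the representatives, and the core edges that are not good. It has $O(\delta m+r\delta^6m)\le\eta m$ edges. In one trial, the expected energy of $H\cup G^+$ is at most twice that of $G$, since $G^+$ consists of a forest dominated by the core and a subgraph of the core. Conditioning on success costs another factor of $2$. So we halve every $B_f$ at the end, and (b) holds.

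For (c), we argue before this halving. Let $e$ be a good core edge with base $a$. If $a=\gr$, its holonomy term vanishes. Otherwise let $g_1,g_2,\dots$ be the owners of the chosen rows at $a$, with repetition. Using \eqref{eq:str} for each $g_j$,
\[
\norm{h_ez_a}\le2r\sum_j\norm{h_{g_j}z_a}\le2r\sum_j\Big(\norm{B_{g_j}z}+\sum_f\norm{C_{g_j,f}}\norm{B_fz}\Big).
\]
Now use \eqref{eq:str} for $e$. We find that $\norm{B_ez}$ is at most a nonnegative combination of the $\norm{B_fz}$, $f\in G^+$, with total coefficient at most $1+4r^2$. Every other image belongs to $H\cup G^+$ itself.

Combining this with Lemma \ref{lem:contract}(b) defines $Q$. After the halving, its row sums are at most $24r^2t_e$, which gives the bound on $\sigma$. To multiply by $Q$ we take sums over the sets $P_e$, which have constant size, and weighted sums along paths in $T$. As in \eqref{eq:quad}, the latter are differences of prefix sums.
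\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:chain}]
The graph $G_i$ has at most $\eta^im$ edges, so the work is $O(m)$. Let $Q$ denote the matrix of the step that produces $H_i$ and $G_{i+1}$. Set $y_f=1$ on the edges and loops of every $H_i$. Working from the last level to the first, set
\[
y_e=1+\frac1{2\sqrt\sigma}\sum_fQ_{e,f}y_f,\qquad\pi_e=\left\lceil(2\eta)^{-i}y_e^2\right\rceil\qquad(e\in G_i).
\]
We claim that $\E y_e^2\le4$, conditioned on the first $i$ steps. Condition also on the next step. By induction and Minkowski's inequality, $\sum_fQ_{e,f}y_f$ has $L^2$ norm at most $2\sum_fQ_{e,f}$. Averaging over that step bounds the norm by $2\sqrt\sigma$, which proves the claim. Hence $\E\Pi\le8m\sum_i2^{-i}=16m$. We repeat the construction until $\Pi\le32m$.

For (a), the first statement holds because $\omega_{0,e}=1$ on $G_0$. By Lemma \ref{lem:reduce}(b), each $G_i$ is dominated by $G$, and so is $\bigcup_iH_i$. So $\E\norm{\hat x}_{A_0}^2\le3\norm{x}_M^2$ in one trial. Conditioning on success doubles this at most.

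For (b), we show by downward induction on $i\le j$ that
\[
\norm{B_ez}\le2^{j/2}(2\sqrt\sigma)^{j-i}y_e\norm{z}_{A_j}\qquad(e\in G_i).
\]
For $i=j$ this holds because $A_j\succeq2^{-j}L_{G_j}$. The inductive step is Lemma \ref{lem:reduce}(c), together with the bound $\norm{B_fz}\le\norm{z}_{A_j}$ for $f\in H_i$. Therefore
\[
\omega_{j,e}B_e^*B_e\preceq(8\sigma/\kappa)^{j-i}y_e^2A_j=\eta^{j-i}y_e^2A_j\preceq(2\eta)^j\pi_eA_j .
\]
For $i>j$ we use $\omega_{j,e}B_e^*B_e\preceq A_j$ and $(2\eta)^j\pi_e\ge1$.

For (c), suppose that $A_\infty z=0$. By Lemma \ref{lem:reduce}(c) and downward induction, $B_ez=0$ on every $G_i$. So $z_V=0$, since $M$ is positive definite. Every copy is joined to $V$ by conformal edges, so $z=0$.

A node that has a parent in $H_i$ appears in no later graph. So the forests combine into one forest. Each $H_i$ has constant height, and the levels $i\ge j$ have $O(\eta^jm)$ edges in total. This gives the bounds on the height and on the number of ancestors.
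\end{proof}

\section{The Bottom Solver}\label{app:bottom}

In this section we prove Lemma \ref{lem:bottom}. We write $M=X+L_G$ for the current matrix and $n$ for its number of vertices. Loops and edges to the ground are absorbed into $X$. Let $\varepsilon$ be a small constant multiple of $1/\log N$. ``With high probability'' means with probability $1-N^{-C}$ for a large constant $C$. The algorithm reports failure if it exceeds the bounds stated below.

\subsection{Sparsification}

We repeatedly halve the edges of small leverage, as in \cite{K}.

\begin{lemma}\label{lem:sparsify}
Let $M$ be positive definite, of size $m\le N^{O(1)}$. With high probability, in expected work $m\log^{O(1)}N$ and depth $\log^{O(1)}N$, we can find a gain Laplacian $\tilde M\approx_\varepsilon M$ with $n\log^{O(1)}N$ edges.
\end{lemma}
\begin{proof}
Let $\delta$ be a small constant multiple of $\varepsilon^2/\log^3N$. Suppose that $G$ has $m\ge n\delta^{-6}$ edges. Run \textsc{DenseForest}, and let $A=M+L_T$.

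Consider the $m_a$ edges that have stretch at most $\delta$ and base $a$. By \eqref{eq:str}, $\norm{B_ez}$ and $\norm{h_ez_a}$ differ by at most $\delta\norm{z}_A$ for each of them. Let $Y_a=\sum_eh_e^*h_e$ and $\mu_e=\operatorname{tr}(h_eY_a^+h_e^*)$. Then
\[
z_a^*Y_az_a\le2(1+m_a\delta^2)\norm{z}_A^2,\qquad\norm{h_ez_a}^2\le\mu_e\,z_a^*Y_az_a,\qquad\sum_e\mu_e\le r .
\]
Hence $\norm{B_ez}^2\le u_e\norm{z}_A^2$, where $u_e=2\delta^2+4\mu_e(1+m_a\delta^2)$. Since $T$ has $O(\delta^6m)$ nodes, the $u_e$ sum to $O(\delta^2m)$ over all bases. \emph{Mark} the edges of stretch at most $\delta$ that have $u_e\le\delta$. The expected number of unmarked edges is $O(\delta m)$.

Suppose that $B_e^*B_e\not\preceq8\delta M$, and fix $x$ with $\norm{B_ex}^2>8\delta\norm{x}_M^2$. If $e$ is marked, then $\norm{\hat x}_A^2>8\norm{x}_M^2$. By domination, this has probability at most $1/4$.

Make $O(\log N)$ independent runs, and call an edge \emph{light} if it is marked in at least half of them. With high probability, every light edge has $B_e^*B_e\preceq8\delta M$. In expectation, only $O(\delta m)$ edges are not light. Keep each light edge with probability $1/2$, doubling $B_e^*B_e$. By Fact \ref{f:chernoff}, the error is $O(\sqrt{\delta\log N})$. The expected number of remaining edges is at most $3m/4$. So with high probability, $O(\log N)$ such rounds leave fewer than $n\delta^{-6}$ edges, with total error at most $\varepsilon$.
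\end{proof}

\subsection{Elimination}

Let $d_v=\sum_{e\ni v}\norm{B_{e,v}}^2$, so that $M_{vv}=d_vI+X_v$. We choose a set $F$ as in \cite{KLPSS}. Take each vertex with probability $1/20$, and keep it if its edges to the other taken vertices account for at most $d_v/5$. The expected size of $F$ is at least $3n/80$. So $O(\log N)$ trials find $|F|\ge n/40$ with high probability. Let $C$ be the set of remaining vertices, and let $\Sc(M)=M_{CC}-M_{CF}M_{FF}^{-1}M_{FC}$.

\begin{lemma}\label{lem:schur}
Let $M$ have size $m\le N^{O(1)}$. With high probability, in expected work $m\log^{O(1)}N$ and depth $\log^{O(1)}N$, we can find a gain Laplacian that is an $\varepsilon$-approximation of $\Sc(M)$.
\end{lemma}
\begin{proof}
Split each edge into $\rho$ parallel edges $B_e/\sqrt\rho$, where $\rho=\log^{O(1)}N$ is chosen below. Orient each resulting edge at random, and extend both of its ends by random walks until they reach $C$. At a vertex $v$, a walk takes the edge $e$ with probability $\norm{B_{e,v}}^2/d_v$.

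This gives a walk $\gamma=(u_0,e_1,\dots,e_t,u_t)$. At each visit to an interior vertex $v$, insert into the product $W_t$ an independent unitary
\[
U=P_v\pm\mathrm i\,(I-P_v^2)^{1/2},\qquad P_v=d_vM_{vv}^{-1},
\]
with a random sign. Call the resulting product $W_\gamma$. We output $X_{CC}$ and the edges or loops
\[
B_\gamma x=\frac{x_{u_0}-W_\gamma x_{u_t}}{(\sum_s\lambda_s^2)^{1/2}} .
\]

We first compute the expectation. Let $a_s=\norm{B_{e_s,u_{s-1}}}$ and $b_s=\norm{B_{e_s,u_s}}$. Given its orientation, the edge $e_s$ generates $\gamma$, with itself in position $s$, with probability
\[
p_s=\frac{\prod_{j<s}b_j^2\prod_{j>s}a_j^2}{\prod_{0<j<t}d_{u_j}}=p_1a_1^2\lambda_s^2 .
\]
So the expected energy of the output edges is $\frac12\sum_\gamma a_1^2p_1\,\E\norm{x_{u_0}-W_\gamma x_{u_t}}^2$, where the sum is over oriented walks.

Expand the square. The coefficients $a_1^2p_1$ sum to $d_u$ over the walks that start at $u$. The coefficients $a_1^2p_1\norm{W_\gamma}^2=b_t^2p_t$ sum to $d_u$ over the walks that end at $u$. With $X_{CC}$, these give the diagonal blocks of $M_{CC}$. Since $\E U=P_v$, the cross terms have the coefficients
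\[
-a_1^2p_1\E W_\gamma=(-1)^{t-1}\,(B_{e_1,u_0}^*B_{e_1,u_1})\,M_{u_1u_1}^{-1}\,(B_{e_2,u_1}^*B_{e_2,u_2})\cdots(B_{e_t,u_{t-1}}^*B_{e_t,u_t}).
\]
For $t=1$ these sum to the off-diagonal blocks of $M_{CC}$. For $t\ge2$ they are the terms of the Neumann series for $-M_{CF}M_{FF}^{-1}M_{FC}$. This series converges by the choice of $F$. Reversing a walk replaces its term by the adjoint. So the expected output is $\Sc(M)$.

We next bound each term. The unitaries add to \eqref{eq:walk} terms of norm $\lambda_sb_s\norm{(I-U)x_{u_s}}$. At $v=u_s$ we have $(I-U)^*(I-U)=2(I-P_v)\preceq2X_v/d_v$ and $b_s^2\le d_v/\rho$. Also $\norm{B_{e_s}x}\le\norm{x}_M/\sqrt\rho$. By Cauchy--Schwarz, $\norm{B_\gamma x}\le3\sqrt{t/\rho}\,\norm{x}_M$. Minimizing over $x_F$ gives
\[
B_\gamma^*B_\gamma\preceq(9t/\rho)\Sc(M).
\]

Each step reaches $C$ with probability at least $4/5$. So discarding the walks with more than $t_0=O(\log N)$ edges changes the expectation by at most $N^{-C}\Sc(M)$. Fact \ref{f:chernoff} now applies, with $\rho=O(t_0\varepsilon^{-2}\log N)$.
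\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bottom}]
We follow the Schur complement chains of \cite{KLPSS}. Sparsify, choose $F$, approximate $\Sc(M)$, and recurse. There are $O(\log N)$ levels. After sparsification, the matrix at each level has $m'\log^{O(1)}N$ edges.

It remains to approximate $M_{FF}^{-1}$. Write $M_{FF}=X'+L$, where $L$ is the sum of $B_e^*B_e$ over the edges inside $F$. Then $X'$ is block diagonal, and
\[
L\preceq\tfrac25\operatorname{diag}(d_vI)\preceq\tfrac12X' .
\]
Let $Z_F=\sum_{i=0}^q(-X'^{-1}L)^iX'^{-1}$, with $q=O(\log(1/\varepsilon))$ odd. For $0\le\tau\le1/2$ we have
\[
0\le\frac{1+\tau}{1-\tau^{q+1}}-(1+\tau)\le2^{2-q}\tau .
\]
Applied to the eigenvalues of $X'^{-1}L$, this gives $0\preceq Z_F^{-1}-M_{FF}\preceq\varepsilon L$.

Let $\hat M$ be $M$ with $Z_F^{-1}$ in place of $M_{FF}$. Since $L\preceq M$, we have $\hat M\approx_\varepsilon M$, and hence $\Sc(\hat M)\approx_\varepsilon\Sc(M)$. Now
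\[
\hat M^{-1}=\begin{pmatrix}I&-Z_FM_{FC}\\0&I\end{pmatrix}
\begin{pmatrix}Z_F&0\\0&\Sc(\hat M)^{-1}\end{pmatrix}
\begin{pmatrix}I&0\\-M_{CF}Z_F&I\end{pmatrix}.
\]
We replace $\Sc(\hat M)^{-1}$ by the operator from the next level. Each level adds $O(\varepsilon)$ to the error, so the total is at most $1/50$.
\end{proof}

\section{Solving Systems in a Forest Chain}\label{app:solve}

In this section we prove Lemma \ref{lem:solve}. The chain is fixed throughout. For a random vector $v$, we write $[v]_A=(\E\norm{v}_A^2)^{1/2}$, which is a norm. A \emph{$j$-solver} is a random linear map $Z$ with
\[
[Zb-A_j^{-1}b]_{A_j}\le\tfrac14\norm{A_j^{-1}b}_{A_j}\quad\text{for all }b .
\]
Each use of a solver or of a sampled matrix has its own independent randomness.

\subsection{One Level of the Recursion}

Let $s_j=32m(2\eta)^j$. Draw an edge $e$ with probability $\pi_e/\Pi$, and let $Y=(\Pi/\pi_e)\omega_{j,e}B_e^*B_e$. A draw takes constant time, from an array that lists each $e$ exactly $\pi_e$ times. We have $\E Y=N_j$, and $Y\preceq s_jA_j$ by Lemma \ref{lem:chain}(b). So $\E\,YA_j^{-1}Y\preceq s_jA_j$.

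Let $\tilde N_j$ be the average of $\lceil s_j/\gamma^2\rceil$ draws, and let $\tilde A_j=A_\infty+\tilde N_j$. Then, for every $z$,
\begin{equation}\label{eq:noise}
[(\tilde A_j-A_j)z]_{A_j^{-1}}\le\gamma\norm{z}_{A_j}.
\end{equation}
We take $d=\lceil3\sqrt\kappa\rceil$ and $\gamma=1/(620d^2)$.

\begin{claim}\label{c:refine}
With $\lceil\log_2(1/\gamma)\rceil$ calls to a $j$-solver $Z$, we can reduce its relative error from $1/4$ to $4\gamma$.
\end{claim}
\begin{proof}
Let $x=A_j^{-1}b$, $x_0=0$ and $x_{t+1}=x_t+Z(b-\tilde A_jx_t)$. All norms are in $A_j$. Let $\Delta_t=[x_t-x]$. By \eqref{eq:noise},
\[
\Delta_{t+1}\le\gamma[x_t]+\tfrac14(\Delta_t+\gamma[x_t])\le\tfrac12\Delta_t+\tfrac54\gamma\norm{x}.
\]
So $\Delta_t\le(2^{-t}+\frac52\gamma)\norm{x}$.
\end{proof}

\begin{claim}\label{c:cheb}
We can build a $j$-solver from $\nu=d\lceil\log_2(1/\gamma)\rceil$ calls to a $(j+1)$-solver and $O(\nu)$ products with sampled matrices $\tilde A_j$ and $\tilde A_{j+1}$.
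\end{claim}
\begin{proof}
Write $A=A_j$, $B=A_{j+1}$ and $x=A^{-1}b$. Unmarked norms are in $A$. Let $a=1+1/\kappa$ and $W=aI-B^{-1}A/\kappa$. The operator $W$ is self-adjoint in the $A$ inner product, and its spectrum lies in $[0,1]$.

Let $T_i$ be the $i$th Chebyshev polynomial, and put $t_i=T_i(a)$ and $u_i=t_ix-T_i(W)x$. Then $u_0=0$, $u_1=B^{-1}b/\kappa$ and
\[
u_{i+1}=2au_i-u_{i-1}+\tfrac2\kappa B^{-1}(t_ib-Au_i).
\]
Also $t_d\ge1+d^2/\kappa\ge10$, so $\norm{u_d/t_d-x}\le\norm{x}/10$.

We run this recurrence with $\tilde A_j$ in place of $A$ and with the solver of Claim \ref{c:refine} in place of $B^{-1}$. Call the iterates $\tilde u_i$. We show by induction that $[\tilde u_i-u_i]\le t_d\norm{x}/10$ for $i\le d$. Note that this implies $[\tilde u_i]\le3t_d\norm{x}$.

Since $B\preceq A\preceq\kappa B$, we have $\norm{B^{-1}g}\le\kappa\norm{g}_{A^{-1}}$. For the same reason, the solver's error on $g$ is at most $4\gamma\kappa\norm{g}_{A^{-1}}$. By \eqref{eq:noise}, the new error made in the step from $\tilde u_i$ is therefore at most
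\[
2\gamma[\tilde u_i]+8\gamma\big(t_i\norm{x}+2[\tilde u_i]\big)\le62\gamma t_d\norm{x}.
\]
The same bound holds for the first step. The recurrence multiplies each such error by a Chebyshev polynomial of the second kind in $W$, of degree less than $d$. That operator has norm at most $d$. So the accumulated error is at most $62d^2\gamma t_d\norm{x}=t_d\norm{x}/10$, which completes the induction. The output $\tilde u_d/t_d$ has relative error at most $1/5$.
\end{proof}

We have $\nu=O(\sqrt\kappa\log\kappa)$ and $\kappa=O(r^4\eta^{-1}\log^5(r/\eta))$. So our choice of $\eta$ ensures that
\begin{equation}\label{eq:branch}
\nu\le(2\eta)^{-3/4},\qquad\text{and hence}\qquad\nu^js_j\le32m(2\eta)^{j/4}.
\end{equation}

\subsection{The Last Level}

Let $J$ be the least integer with $(2\eta)^{J/4}\le\log^{-C}m$, for a large absolute constant $C$. Then $\nu^J=\log^{O(1)}m$, and $s_J\ge1$ for large $m$.

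Once and for all, draw $O(s_J\log m)$ edges to form $\tilde N$. By Fact \ref{f:chernoff}, $A_\infty+\tilde N\approx_{1/50}A_J$ with probability $1-m^{-3}$. Let $S_*$ consist of the ends of these edges and all their ancestors. By Lemma \ref{lem:chain}(c), $|S_*|=O(s_J\log^2m)$.

Let $P$ be the Schur complement of $A_\infty$ onto $S_*$. Eliminating the other nodes removes subtrees that hang from $S_*$, and only affects diagonal blocks. So $P$ is the Laplacian of the forest on $S_*$ plus a positive semidefinite block diagonal matrix. Thus $P+\tilde N$ is a gain Laplacian of size $O(|S_*|)$. Apply Lemma \ref{lem:bottom} to it with $N=m$, obtaining $Z'$. Let $\mathcal B$ be the event that both the sampling and this construction succeed.

Given $b$, let $x^0=A_\infty^{-1}b$. We return $A_\infty^{-1}(b+z)$, where $z$ is supported on $S_*$ and equals
\[
z=P\big(Z'Px^0_{S_*}-x^0_{S_*}\big).
\]
This vector equals $Z'Px^0_{S_*}$ on $S_*$, and it satisfies the equations outside $S_*$ exactly. So it is the result of block elimination on $A_\infty+\tilde N$, with $Z'$ in place of the inverse of the Schur complement. On $\mathcal B$, this operator is a $1/25$-approximation of $A_J^{-1}$, and hence a $J$-solver. Claim \ref{c:cheb} then yields a $0$-solver, conditioned on $\mathcal B$.

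\subsection{Work and Depth}

A recursive call cannot afford to write down whole vectors. We first factor $A_\infty$ by eliminating nodes from the leaves upward. This creates no fill, and it takes $O(m)$ work. Suppose that a set $S$ is closed under taking ancestors and that $z$ is supported on $S$. Forward substitution only moves values from a node to its parent, and backward substitution only moves them from a parent to its children. So we can compute $A_\infty^{-1}z$ on $S$ in $O(|S|)$ work and polylogarithmic depth.

The samples do not depend on the right-hand side, so we draw all of them in advance. By \eqref{eq:branch}, a call at level $j<J$ and its descendants together use $O(\sum_{i\ge j}\nu^{i-j}s_i)=O(s_j)$ samples. Let $S$ consist of $S_*$, the ends of those samples, and their ancestors. By Lemma \ref{lem:chain}(c),
\[
|S|=O((j+1)s_j+|S_*|).
\]
We find $S$ by searching upward from the samples. Sparse vectors are stored as lists, and one scratch array of length $O(m)$ serves to index them.

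A call with right-hand side $b$ receives only the restriction of $A_\infty^{-1}b$ to $S$. It represents each right-hand side as $\alpha b+z$, and each iterate as $A_\infty^{-1}(\alpha b+z)$, by the pair $(\alpha,z)$. Here $\alpha$ is a scalar and $z$ is supported on $S$. It returns such a pair. We check that every operation preserves this form and costs $O(|S|)$ work.
\begin{itemize}
\item Linear combinations act on the pairs.
\item For an iterate $u=A_\infty^{-1}(\alpha b+z)$, we have $\tilde A_ju=\alpha b+z+\tilde N_ju$. The last term is supported on $S$ and depends only on the restriction of $u$ to $S$, which we can compute. The same holds for $\tilde A_{j+1}$.
\item To make a recursive call on $\alpha b+z$, we compute $A_\infty^{-1}(\alpha b+z)$ on the set of that call, which is contained in $S$. If the call returns $(\alpha',z')$, the result is $(\alpha'\alpha,\ \alpha'z+z')$.
\end{itemize}
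The $J$-solver has the same interface, with $S=S_*$, and it costs $s_J\log^{O(1)}m$ work. At the top level, two full solves in $A_\infty$ convert the input and the output.

There are $\nu^j$ calls at level $j$. By \eqref{eq:branch} and the choice of $J$, the total work is
\[
O\Big(m+\sum_{j<J}(j+1)\nu^js_j\Big)+\nu^Js_J\log^{O(1)}m=O(m).
\]
There are $O(\nu^J)=\log^{O(1)}m$ calls in all. Apart from its recursive calls, each has polylogarithmic depth. This proves Lemma \ref{lem:solve}. \qed

\end{document}
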